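# Open adelic image at all but finitely many algebraic points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field and let $1\le r\le g/120$. We prove that for a density one set of $r$-dimensional complete intersections $X$ over $K$ in the moduli space of principally polarized abelian varieties of dimension $g$, all but finitely many points of $X(\overline K)$ have open adelic Galois image. There is no restriction on the degree or the height of the points. In particular $X$ satisfies the Zilber–Pink conjecture. Along the way we bound the ramification of points with non-open image on an arbitrary Hodge generic subvariety of dimension at most $g-8$.

## 1. Introduction

Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $F$. Its $\ell$-adic representations combine into a homomorphism
$$\rho_A:\mathrm{Gal}(F)\to \mathrm{GSp}_{2g}(\widehat{\mathbb Z}).$$
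We call $A$ *exceptional* if the image of $\rho_A$ is not open. Fix $n\ge3$. Let $S$ be the moduli scheme of such varieties with a symplectic isomorphism $A[n]\cong(\mathbb Z/n)^g\times\mu_n^g$. It has relative dimension $m=g(g+1)/2$. A point $x\in S(\overline{\mathbb Q})$ is exceptional if $A_x$ is.

The independence theorems of Serre [Se] and of Böckle, Gajda and Petersen [BGP] reduce the study of an adelic image to that of its $\ell$-adic factors. The application which motivates [BGP] is adelic openness. On a subvariety of $S$ with Zariski dense monodromy, openness holds at the generic point, and one would like to know at which closed points it fails. For curves there is the following result.

**Theorem 1.1** (Cadoret–Tamagawa [CT], Cadoret [Ca]). *A curve in $S$ over a number field, with Zariski dense monodromy, has only finitely many exceptional points of each given degree.*

Much more is expected. By the Mumford–Tate conjecture, the exceptional points should be those lying on proper special subvarieties. By the Zilber–Pink conjecture [Pi], such points should not be Zariski dense in a Hodge generic subvariety of dimension at most $g-2$, even when all degrees are taken together.

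Both conjectures are open. As far as I know, the established cases of Zilber–Pink for Hodge generic subvarieties of $S$, or of powers of the modular curve, over $\overline{\mathbb Q}$ concern curves and rest on height bounds (cf. [HP], [DO], [OA], [Pa]). The problem over $\mathbb C$ has been reduced to the one over $\overline{\mathbb Q}$ in [GZP]. Over rational bases of any dimension, Zywina [Zy] proves that the exceptional rational points have density zero. The Bombieri–Lang conjecture, of which a proof has been announced (cf. [Tu, §1.4]), concerns points over a fixed number field.

Our main result treats almost all subvarieties of small dimension. Fix a projective embedding over $\mathbb Q$ of the minimal compactification $S^*$ of $S$, and fix degrees $d_1,\dots,d_{m-r}\ge8$. Let $B$ be the affine space of tuples of forms of these degrees. For $b\in B$, let $X_b\subset S^*$ be the zero locus of $b$. Densities in $B(\mathcal O_K)$ are taken in growing cubes with respect to a $\mathbb Z$-basis.

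**Theorem 1.2** (cf. Section 8). *Let $K$ be a number field and $1\le r\le g/120$. For a density one set of $b\in B(\mathcal O_K)$, the scheme $X_b$ is a smooth projective subvariety of $S_K$ of dimension $r$, and $X_b(\overline K)$ contains only finitely many exceptional points.*

For these $b$, the union of all proper special subvarieties therefore meets $X_b$ in a finite set. This is the Zilber–Pink conjecture for $X_b$. At all but finitely many $x\in X_b(\overline K)$, the Mumford–Tate group and all $\ell$-adic monodromy groups equal $\mathrm{GSp}_{2g}$. Hence the Mumford–Tate conjecture holds for $A_x$, and the Hodge and Tate conjectures hold for its powers.

The theorem says nothing about the remaining points, and the finiteness is not effective. I do not know how to remove the density zero set of parameters. The main step of the proof, however, applies to every subvariety.

**Theorem 1.3** (cf. Proposition 5.1). *Let $X\subset S_K$ be a smooth, geometrically irreducible, locally closed, Hodge generic subvariety with $1\le\dim X\le g-8$. There are integers $N,c$ and a model $\mathcal U$ over $\mathcal O_K[1/N]$ of a dense open subset $U\subset X$ with the following property. If $x\in U(\overline K)$ is exceptional, then $K(x)$ has ramification index at most $c$ at every place prime to $N$ at which $x$ is integral on $\mathcal U$.*

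The proof of Theorem 1.2 uses no heights and takes place at a single prime $p$. It has three parts.

(i) We show that exceptional points lie within a fixed distance of unramified points. Modulo $p$, a very ramified point is a long arc. Reparametrizing this arc produces a family of approximate solutions of the equations that define a Tate class, and functional transcendence forbids such a family.

(ii) By (i), the tuples $(x,\sigma x,\sigma^2x,\dots)$ of Frobenius conjugates lie in finitely many affinoids. There they satisfy an overdetermined system of analytic equations. This gives finiteness, unless $X$ has a point over a small finite field whose Frobenius has an eigenvalue of large multiplicity.

(iii) Such points are so rare in $S$ that a random $X$ misses all of them. We deduce this from Borel's vanishing theorem for the cohomology of $\mathrm{Sp}_{2g}(\mathbb Z)$.

The division into ramified and unramified points follows the work of Coleman [Co] and Buium [Bu] on the Manin–Mumford conjecture. Dogra and Pandit [DP] have extended that work to Zilber–Pink for curves in abelian varieties. The combination in (ii) of $p$-adic period maps, Frobenius centralizers and Ax–Schanuel is due to Lawrence and Venkatesh [LV]. Cadoret and Stix have announced applications of $p$-adic period maps to the sparsity of exceptional points.

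Section 3 contains the dimension counts and Section 4 the transcendence statements. Parts (i), (ii) and (iii) occupy Sections 5, 6 and 7, and Section 8 assembles them.

## 2. Notation

We assume $g\ge32$ in Proposition 3.3 and Section 6. Elsewhere $g\ge 9$ suffices unless more is stated.

Let $V$ be a symplectic space of dimension $2g$. Its Lagrangian Grassmannian $\mathrm{LG}$ has dimension $m$. We write $R(V)$ for the $\mathrm{Sp}(V)$-stable complement of the invariants in $\mathrm{End}(\mathrm{End}\,V)$. A Lagrangian $L$ defines the filtration $\mathrm{Fil}^0=V\supset\mathrm{Fil}^1=L\supset\mathrm{Fil}^2=0$, and hence a filtration $\mathrm{Fil}_L$ of $R(V)$.

Let $\mathcal H$ be the first de Rham cohomology of the universal abelian scheme, with its Hodge filtration and Gauss–Manin connection. Put $\mathcal R=R(\mathcal H)$. We invert once and for all a multiple of $n$, so that $\mathcal R$ is a direct summand of $\mathrm{End}(\mathrm{End}\,\mathcal H)$.

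For $x\in S(\overline K)$, let $G_{x,p}$ be the Zariski closure of the image of $\mathrm{Gal}(K(x))$ on $H^1(A_{x,\overline K},\mathbb Q_p)$. We use three known facts.

* The group $G_{x,p}^\circ$ is reductive [Fa].
* If $G_{x,p}\supset\mathrm{Sp}_{2g}$ for one prime $p$, then $x$ is not exceptional ([Bog], [Ca]).
* The group $G_{x,p}^\circ$ is contained in the Mumford–Tate group [De3]. So algebraic points of proper special subvarieties are exceptional.

The *monodromy group* of an irreducible subvariety of $S^k_{\mathbb C}$ is the identity component of the Zariski closure in $\mathrm{Sp}_{2g}^k$ of the monodromy of its smooth locus. It is semisimple [De1]. For $k=1$ it equals $\mathrm{Sp}_{2g}$ if the subvariety has positive dimension and contains a Hodge generic point [An].

## 3. Concepts from group theory

In this section the base field is algebraically closed of characteristic zero. An algebraic subgroup $H\subset\mathrm{GSp}(V)$ is called *small* if $H^\circ$ is reductive and $H\not\supset\mathrm{Sp}(V)$.

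**Lemma 3.1.**

(a) *A connected small subgroup fixes a nonzero vector of $R(V)$.*

(b) *Let $\Pi\subset R(V)$ be a nonzero subspace. The closed set of $L\in\mathrm{LG}$ with $\Pi\cap\mathrm{Fil}^0_L\ne0$ has codimension at least $g-2-\dim\Pi$.*

*Proof.* (a) We may assume that $H$ contains the scalars. If $\mathfrak h\cap\mathfrak{sp}=0$, then $H$ acts trivially on $R(V)$. Otherwise take an $H$-equivariant projector of $\mathrm{End}\,V$ onto $\mathfrak h\cap\mathfrak{sp}$. It is not $\mathrm{Sp}(V)$-equivariant, so its component in $R(V)$ is nonzero.

(b) It suffices to obtain codimension $g-3$ when $\Pi$ is a line. The lines which violate this bound form a closed $\mathrm{Sp}(V)$-stable subset of $\mathbb P(R(V))$. If this subset is nonempty, it contains the line of a highest weight vector $t$, by Borel's fixed point theorem. The weight of $t$ is $(\lambda_1,\dots,\lambda_4,0,\dots,0)\neq0$ with $\lambda_i\ge0$.

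The locus attached to $t$ is stable under the Borel subgroup. So it is a union of orbits of coordinate Lagrangians
$$L_I=\langle e_i\ (i\in I),\ e_{-i}\ (i\notin I)\rangle .$$
The condition $t\in\mathrm{Fil}^0_{L_I}$ reads $\sum_{i\in I}\lambda_i\ge\sum_{i\notin I}\lambda_i$, and this forces $I$ to meet $\{1,2,3,4\}$. Hence every $L$ in the locus meets $\langle e_1,\dots,e_4\rangle$ nontrivially. The Lagrangians through a given line have codimension $g$, so the locus has codimension at least $g-3$. This is a contradiction. ∎

We say that $L$ is *adapted* to $H$ if it is the weight one space of a cocharacter of $H$ with weights $0$ and $1$ on $V$. The adapted Lagrangians form finitely many $H^\circ$-orbits, and each orbit is a flag variety. An adapted Lagrangian is compatible with every $H^\circ$-stable decomposition of $V$.

**Lemma 3.2.** *There are finitely many conjugacy classes of connected reductive subgroups $M\subset\mathrm{GSp}(V)$, whose adapted Lagrangians form sets of dimension at most $g^2/4+g$, such that every small $H$ has one of the following properties.*

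(I) *$H$ stabilizes a nondegenerate subspace of dimension $2a$ with $0<a\le g/2$.*

(II) *$H$ normalizes a group $M\supset H^\circ$ in one of these classes.*

*Proof.* Assume that (I) fails. Then $V$ is irreducible under $H$, or it is the sum of two irreducible Lagrangians. By Clifford's theorem, either $H^\circ$ is irreducible on $V$, or all its irreducible constituents have dimension at most $g$.

Let $Z$ be the connected center of $H^\circ$. Let $Z'$ be the connected center of the centralizer of $Z$ in $\mathrm{GSp}(V)$, and put $M=H^\circ Z'$. Then $H$ normalizes $M$. Since $Z'$ is scalar on each weight space of $Z$, the groups $M$ and $H^\circ$ have the same stable subspaces. There are finitely many classes of Levi subgroups, and each has finitely many classes of connected semisimple subgroups. So the groups $M$ fall into finitely many classes. It remains to bound the dimension of the $M$-orbit of an adapted $L$.

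Suppose that $M$ is reducible. Write $V$ as an orthogonal sum of minimal nondegenerate stable subspaces $V_j$. Each $V_j$ is irreducible of dimension $d\le g$, or it is the sum of two isotropic irreducible subspaces of dimension $d\le g$. The possibilities for $L\cap V_j$ have dimension at most $d(d+2)/8$ in the first case and $d^2/4$ in the second. Both numbers are at most $\dim V_j\cdot(g+2)/8$. Summing over $j$ gives the bound $g(g+2)/4$.

Suppose that $M$ is irreducible. The orbit has dimension at most $\frac12\dim M^{\rm der}$. If $M^{\rm der}$ is not almost simple, then $V$ is a tensor product of two self-dual representations of dimension at least $2$. Hence $\dim M^{\rm der}\le g(g+1)/2+3$. If $M^{\rm der}$ is almost simple, then $\dim M^{\rm der}\le6g$. Indeed, an irreducible simple subalgebra of $\mathfrak{gl}(V)$ other than $\mathfrak{sl}(V)$, $\mathfrak{so}(V)$ and $\mathfrak{sp}(V)$ has dimension at most $3\dim V$ (cf. the tables in [Lü]). In both cases the orbit has dimension at most $g^2/4+g$. ∎

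**Proposition 3.3.** *Let $g\ge32$. In each of the following cases, $Y\subset\mathrm{LG}^k$ has codimension at least $kg/10$.*

(a) *$k=10$, and $Y$ is the closure of the set of tuples adapted to a common small subgroup.*

(b) *$F\in\mathrm{GSp}(V)$ is semisimple, with all eigenvalues of multiplicity at most $kg/5$, and $Y$ is the closure of the set of tuples adapted to a common small subgroup containing $F$.*

*Proof.* A fixed subspace as in (I) imposes $a(g-a)$ conditions on each Lagrangian. A fixed $M$ as in (II) imposes at least $g^2/4-g/2$ conditions.

(a) The subspace depends on $4a(g-a)$ parameters, and $M$ depends on at most $2g^2+g$. The resulting codimensions are at least $6a(g-a)$ and $g^2/2-6g$. Both are at least $g$.

(b) Now the subspace $V_1$ and the group $M$ are fixed by $F$. The tangent space to the fixed locus at $V_1$ is $\mathrm{Hom}_F(V_1,V/V_1)$, which has dimension at most $2a\cdot kg/5$. This gives codimension at least $ka(g-a-2g/5)\ge kg/10$.

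Since $F$ is semisimple, the tangent space to the fixed locus at $M$ is a quotient of $\mathfrak{sp}^F$. The latter has dimension at most $g(kg/5+1)$. This gives codimension at least $k(g^2/20-3g/2)\ge kg/10$. ∎

## 4. Monodromy groups: transcendence and order of contact

Let $X\subset S_{\mathbb C}$ be smooth, irreducible and locally closed, of dimension $1\le r\le g-8$. We consider two conditions.

**(M1)** Every irreducible curve in $X$ has monodromy group $\mathrm{Sp}_{2g}$.

**(M2)** Every irreducible curve in $X\times X$ which lies neither in the diagonal nor in a fibre of a projection has monodromy group $\mathrm{Sp}_{2g}^2$.

An *arc* is a point with values in $\mathbb C[[s]]$. The connection trivializes $\mathcal H$ along an arc. So an arc in $S^k$ has a *period*, which is an arc in $\mathrm{LG}^k$.

**Lemma 4.1.** *Let $\gamma$ be a nonconstant arc in $X^k$ whose period lies in a closed subset $Y\subset\mathrm{LG}^k$. If the Zariski closure $W$ of $\gamma$ has monodromy group $\mathrm{Sp}_{2g}^k$, then $\operatorname{codim}Y<kr$.*

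*The hypothesis on $W$ holds if the components of $\gamma$ are nonconstant and pairwise distinct, and $X$ satisfies (M1) and, when $k>1$, also (M2).*

*Proof.* Let $D\subset\mathbb H_g^k\times S^k$ be the graph of the uniformization. The Ax–Schanuel theorem [MPT, Thm. 1.1] states the following for an algebraic subvariety $T\subset \mathbb H_g^k\times S^k$. Every component of $T\cap D$ of dimension greater than $\dim T-km$ projects into a proper weakly special subvariety.

Take $T=Y\times W$. The arc lifts to a component of $T\cap D$ of positive dimension, whose projection is Zariski dense in $W$. Since $W$ has full monodromy, it lies in no proper weakly special subvariety. Hence $1\le\dim W-\operatorname{codim}Y$.

For the last assertion, restrict to a general curve in $W$. This shows that the monodromy group surjects onto every factor and every pair of factors. It is therefore the full product, by Ribet's lemma [Ri]. ∎

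Let $x\in X$ and let $\Pi\subset\mathcal R_x$ be a nonzero subspace. Choose local coordinates $\varepsilon_1,\dots,\varepsilon_r$ at $x$, generating the maximal ideal $\mathfrak m$. Parallel transport of $\Pi$, followed by projection to $\mathcal R/\mathrm{Fil}^0$, is given by a matrix $\Theta(\varepsilon)$ of power series with $\dim\Pi$ columns. Let $I(x,\Pi)$ be the ideal of its minors of size $\dim\Pi$.

**Definition 4.2.** The pair $(x,\Pi)$ has *order at most $h$* if $\mathfrak m^h\subset I(x,\Pi)+\mathfrak m^{h+1}$. This makes sense for the geometric fibres of any smooth morphism $\mathcal X\to T$, where $\mathcal X$ maps to $S$ and $h!$ is invertible. We say that $\mathcal X$ has *order at most $h$* if all pairs with $\dim\Pi=6$ do.

The pairs of order at most $h$ form an open subset of a Grassmann bundle. In characteristic zero these subsets increase with $h$, by Nakayama's lemma, and so they stabilize. Thus the pairs of infinite order form a closed set, and the finite orders are bounded. A pair has infinite order exactly when $I(x,\Pi)$ vanishes on a nonconstant arc.

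**Lemma 4.3.**

(a) *If $X$ satisfies (M1), then all pairs with $\dim\Pi\le6$ have finite order.*

(b) *Let $Z\subset X$ be the closed set of points which carry a line of infinite order. Then $Z$ contains no Hodge generic point, and $X\smallsetminus Z$ satisfies (M1).*

*Proof.* A pair of infinite order with $\dim\Pi\le6$ yields a nonconstant arc through $x$. By Lemma 3.1(b), its period lies in a set of codimension at least $g-8\ge r$. By Lemma 4.1, the Zariski closure of the arc does not have full monodromy. This proves (a) and the first claim of (b).

Let $C\subset X$ be a curve whose monodromy group is not $\mathrm{Sp}_{2g}$. By Lemma 3.1(a), $\mathcal R$ has nonzero horizontal sections on a finite cover of the smooth locus of $C$. By the theorem of the fixed part [De1], they form a constant sub-variation of weight zero. Hence a nonzero one lies in $\mathrm{Fil}^0$, and $C\subset Z$. ∎

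**Lemma 4.4.** *Let $1\le r\le g-8$. There is a dense open subset $B^\circ\subset B_{\mathbb Q}$ such that for $b\in B^\circ(\mathbb C)$, the scheme $X_b$ is a smooth irreducible projective subvariety of $S$ of dimension $r$ which satisfies (M1) and (M2).*

*Proof.* The boundary of $S^*$ has codimension $g>r$. So Bertini's theorem gives everything except (M1) and (M2). We show that these two conditions define subsets of $B$ which are constructible over $\mathbb Q$ and contain the very general point.

By Lemma 4.3, (M1) holds if and only if $X_b$ carries no line of infinite order. This is a constructible condition. Lemma 3.1, applied to generic Mumford–Tate groups, shows that proper special subvarieties have codimension at least $g-3>r$. There are countably many of them, so a very general $X_b$ misses them all. Such an $X_b$ satisfies (M1).

Now assume (M1). Consider triples $(x,x',f)$, where $x\ne x'$ are points of $X_b$ and $f:\mathcal H_x\to\mathcal H_{x'}$ is a symplectic isomorphism. The requirement that the parallel transport of $f$ respect the Hodge filtration defines an ideal in the completed local ring of $X_b\times X_b$. As above, the triples for which this ideal has infinite colength form a closed set. We claim that (M2) fails exactly when there is such a triple.

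Such a triple gives an arc off the diagonal whose period lies in the graph of $f$, which has codimension $m\ge2r$. Both components of the arc are nonconstant, because the period map is an immersion. By Lemma 4.1, (M2) fails.

Conversely, suppose that a curve violates (M2). By Goursat's lemma, the two irreducible local systems become isomorphic on a finite cover of its smooth locus. The isomorphisms span a sub-variation of rank one and weight zero. Hence they respect the Hodge filtration, and we obtain a triple as above. This proves the claim, so (M2) is constructible.

The last argument also shows that a curve violating (M2) lies on a Hecke correspondence. There are countably many of these, each of dimension $m$. Two distinct points impose $2(m-r)>m$ independent conditions on $b$. Therefore a very general $X_b\times X_b$ meets no Hecke correspondence outside the diagonal. ∎

## 5. Ramification of exceptional points

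Let $v$ be the valuation of $\mathbb C_p$ with $v(p)=1$, and let $\mathcal O$ be its ring of integers. For rational $s$, we write $p^s$ for an element of valuation $s$. Put $\kappa=\overline{\mathbb F}_p$, $W=W(\kappa)$ and $E_0=W[1/p]$.

Let $\mathcal X\to S$ be a morphism, where $\mathcal X$ is smooth over $W$ of relative dimension $r$ and has order at most $h$. Let $c\ge h$ be the number of monomials of degree less than $h$ in $r$ variables. We put
$$\theta=\frac1{10},\qquad \delta=\frac{\theta}{2c},$$
and we assume $p>50c$.

**Proposition 5.1.** *Let $x\in\mathcal X(\overline{\mathbb Z}_p)$ map to an exceptional point of $S$. Then $x$ is congruent modulo $p^\delta$ to a point of $\mathcal X(W)$, and $[E_0(x):E_0]\le c$.*

We first collect what we need about crystals (cf. [BO], [Fo]).

*Transport.* Let $\Lambda$ be a $W$-algebra with an ideal $J$ such that $J^{2c}=0$. For points $a\equiv b \pmod J$ of $\mathcal X(\Lambda)$, Taylor's formula gives an isomorphism $\tau(b,a):\mathcal R_a\to\mathcal R_b$. These isomorphisms are transitive and commute with homomorphisms of such pairs $(\Lambda,J)$.

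Over $\mathcal O$, the full Taylor series converges for $a\equiv b\pmod{p^\delta}$. Its terms of degree $i$ have valuation at least $i\delta$ if $i<p$, and at least $i(\delta-\frac1{p-1})>1$ if $i\ge p$. Modulo $p^\theta$ it therefore reduces to the truncated series.

*The Tate class.* Let $x$ be as in the proposition, with reduction $\bar x$. Choose a lift $x_0\in\mathcal X(W)$ of $\bar x$ and étale coordinates $z_1,\dots,z_r$ centered at $x_0$.

By Lemma 3.1(a), an open subgroup of the Galois group fixes a nonzero vector of $R(H^1(A_x,\mathbb Q_p))$. The crystalline comparison theorem turns it into a Frobenius invariant vector of $R(H^1_{\rm cris}(A_{\bar x}/W))[1/p]$, which lies in the $\mathrm{Fil}^0$ attached to $x$. Equivalently, we obtain a nonzero horizontal section $t$ of $\mathcal R$ on the open residue disc of $\bar x$. It is defined over $E_0$, it is Frobenius invariant, and
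$$t(x)\in\mathrm{Fil}^0 .$$

The section $t$ is unbounded in general. The next lemma shows that, along a curve and up to a fixed precision, it nevertheless stays in a subbundle of rank six. We put $\Lambda=\mathcal O/p^\theta$ from now on.

**Lemma 5.2.** *Let $y\in\mathcal X(W[[w]])$ satisfy $y(0)=x_0$, and let $w_0\in\mathcal O$ have valuation $\rho$ with $0<\rho<\delta$. Choose $\lambda\in\mathbb C_p$ such that $t(y(w_0))/\lambda$ is primitive. There is a direct summand $\Pi$ of rank $6$ of the $\kappa[[w]]$-module $y^*\mathcal R/p$ such that*
$$t\big(y(w_0+p^\delta\xi)\big)/\lambda \bmod p^\theta\quad\text{lies in}\quad\Pi\otimes_{\kappa[[w]]}\Lambda[\xi].$$
*Here $\xi$ is a variable and $w$ acts as $w_0+p^\delta\xi$.*

*Proof.* Write $t(w)$ for the coordinate vector of $y^*t$ in a basis of $y^*\mathcal R$. For $s>0$ put $v_s(\sum a_iw^i)=\min_i(v(a_i)+is)$. For vectors, take the minimum over the coordinates.

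The Frobenius of $\mathcal H$ and $p$ times its inverse are both integral. So Frobenius invariance reads $t(w)=\Phi(w)\,t^\sigma(w^p)$, where $p^2\Phi$ has entries in $W[[w]]$ and $\sigma$ is the Frobenius of $W$. Hence
$$v_s(t)\ge v_{ps}(t)-2. \tag{1}$$
Put $\rho'=\rho/2$. Choose a coordinate $t_1$ with $v_{\rho'}(t_1)=v_{\rho'}(t)$, and let $D_1$ be the largest exponent at which this minimum is attained. Then
$$v_{\rho'/p}(t)\le v_{\rho'}(t)-D_1\rho'(1-1/p).$$
With (1) this gives $D_1\le4.1/\rho$.

Put $l=\lceil2/\rho\rceil$ and $Q=w^lt_1$. On the disc $v(w)\ge\rho'$, the function $Q$ has Weierstrass degree
$$D=D_1+l\le6.15/\rho .$$

For a function $f$ on this disc, let $v_*(f)$ be the Gauss valuation of $f(w_0+p^\delta\xi)$. Then $v_*\ge v_{\rho'}$ and $v_*(w)=\rho$. Since $t$ is horizontal, we have $v_*(t)=v(\lambda)$.

Let $N$ be the $W[[w]]$-module generated by the coordinates of $t$. For $f\in N$, Weierstrass division over $E_0$ gives $f=qQ+f_0$, where $f_0$ is a polynomial of degree less than $D$ and $v_{\rho'}(q)\ge-l\rho'$. Consequently
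$$v_*(qQ)\ge-l\rho'+l\rho+v(\lambda)\ge v(\lambda)+1 .$$
The polynomials over $E_0$ of degree less than $D$ with $v_*\ge v(\lambda)$ form a free $W$-module of rank $D$. So the image $\overline N$ of $\lambda^{-1}N$ in $(\mathcal O/p)[\xi]$ has dimension at most $D$ over $\kappa$.

Decompose $\overline N$ into cyclic $\kappa[[w]]$-modules. Since $7\cdot0.9>6.15$, at most six of them have length $\ge0.9/\rho$. The generator of any other summand is killed modulo $p$ by some $w^i$ with $i\rho<0.9$. The Gauss valuation is multiplicative, so this generator vanishes modulo $p^\theta$.

Thus $t/\lambda\equiv\sum_{i=1}^6f_is_i(w)\pmod{p^\theta}$, with $f_i\in\Lambda[\xi]$ and $s_i\in y^*\mathcal R/p$. Take for $\Pi$ a direct summand of rank six which contains the $s_i$. ∎

*Proof of Proposition 5.1.* Let $E=E_0(x)$, with degree $e$ over $E_0$ and uniformizer $u$. Modulo $p$ we can write
$$z_i(x)=\sum_{0<\nu<e}a_{i,\nu}u^\nu,\qquad a_{i,\nu}\in\kappa .$$
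Consider the statement

$(\ast_j)$ if $\nu<\delta e$ and $a_{i,\nu}\ne0$, then $p^j$ divides $\nu$.

It holds for $j=0$. We show that $(\ast_j)$ implies $(\ast_{j+1})$ as long as $p^j<\delta e$. It follows that $a_{i,\nu}=0$ for all $\nu<\delta e$, which means that $x\equiv x_0\pmod{p^\delta}$.

Assume $(\ast_j)$ and $p^j<\delta e$. Using Teichmüller lifts, define $y$ by
$$z_i(y)=\sum_{\nu<\delta e}[a_{i,\nu}]\,w^{\nu/p^j}.$$
Put $w_0=u^{p^j}$ and $x'=y(w_0)$, so that $x'\equiv x\pmod{p^\delta}$. Apply Lemma 5.2 with $\lambda\in E$. Let $\Lambda_E=\kappa[u]/(u^{\lceil\theta e\rceil})$ be the image of $\mathcal O_E$ in $\Lambda$. Let $s\in\mathcal R_{x'}\otimes\Lambda_E$ be the class of $t(x')/\lambda$. This vector is unimodular, and
$$\tau(x,x')s\in\mathrm{Fil}^0. \tag{2}$$

*Step 1: reparametrization.* Choose $\eta$ with $v(\eta)=\delta/p^j$. Since $v(\eta)>v(u)$, there is a homomorphism of $\kappa$-algebras
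$$\psi:\Lambda_E\to\Lambda[\xi],\qquad u\mapsto u+\eta\xi,$$
and it does not decrease valuations. We have $\psi(w_0)=w_0+\eta^{p^j}\xi^{p^j}$. Hence the points $x'$, $\psi x'$ and $\psi x$ of $\mathcal X(\Lambda[\xi])$ are congruent modulo $p^\delta$.

Over $\Lambda_E[\epsilon]/(\epsilon^{2c})$, consider the image of $\tau(y(w_0+\epsilon),x')s$ in the quotient by $\Pi$, taken at $w=w_0+\epsilon$. In a basis of this quotient defined over $\kappa[[w]]$, write the image as $\sum_i c_i\epsilon^i$. By Lemma 5.2 it vanishes for $\epsilon=p^\delta\xi$. This says that $v(c_i)\ge\theta-i\delta$ for all $i$.

Therefore $\sum_i\psi(c_i)\epsilon^i=0$ for every $\epsilon\in p^\delta\Lambda[\xi]$. Taking $\epsilon=w_0-\psi(w_0)$, we find that the unimodular vector
$$s'=\tau(x',\psi x')\,\psi(s)$$
lies in $\Pi(w_0)\otimes_{\Lambda_E}\Lambda[\xi]$. Here $\Pi(w_0)\subset\mathcal R_{x'}\otimes\Lambda_E$ is the fibre of $\Pi$ at $w=w_0$. It does not depend on $\xi$.

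Applying $\psi$ to (2) gives
$$\tau(\psi x,x')s'\in\mathrm{Fil}^0. \tag{3}$$

*Step 2: the point $\psi x$ hardly moves.* Let $\Theta(\varepsilon)$ be the matrix of the transport of $\Pi(w_0)$ from $x'$ to the point with coordinates $z(x')+\varepsilon$, followed by projection to $\mathcal R/\mathrm{Fil}^0$. We keep the terms of degree less than $2c$. Let $I\subset\Lambda_E[[\varepsilon_1,\dots,\varepsilon_r]]$ be the ideal of its $6\times6$ minors. By (3) and Cramer's rule, $I$ vanishes at $\varepsilon=z(\psi x)-z(x')$.

Since $\mathcal X$ has order at most $h$, Nakayama's lemma shows that $\Lambda_E[[\varepsilon]]/I$ is generated by $c$ elements over $\Lambda_E$. By Cayley–Hamilton, there are monic polynomials $P_i$ of degree $c$ over $\Lambda_E$ with $P_i(\varepsilon_i)\in I$. Hence
$$P_i\big(z_i(\psi x)-z_i(x')\big)=0\quad\text{in }\Lambda[\xi].$$
Lift $P_i$ to $\mathcal O$ and split it into linear factors. After substitution, one of the factors has Gauss valuation at least $\theta/c=2\delta$. So all nonconstant coefficients of the polynomial
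$$z_i(\psi x)=\sum_\nu a_{i,\nu}(u+\eta\xi)^\nu$$
have valuation at least $2\delta$.

*Step 3: the exponents.* For $0\le l\le j$, the coefficient of $\xi^{p^l}$ is
$$\eta^{p^l}\sum_\nu\binom{\nu}{p^l}a_{i,\nu}u^{\nu-p^l}.$$
Its nonzero terms have distinct valuations, so each of them has valuation at least $2\delta$. Suppose that $a_{i,\nu}\ne0$ and that $\nu$ is exactly divisible by $p^l$. Then the binomial coefficient is prime to $p$. Since $v(\eta^{p^l})\le\delta$, we obtain $\nu/e>\delta$. This proves $(\ast_{j+1})$, and with it the first assertion.

*Step 4: the degree.* Scale $t$ by an element of $E_0$ so that $t(x_0)$ is primitive. Let $I_t$ be the ideal generated by the coordinates of $t$ modulo $\mathrm{Fil}^0$, in the Tate algebra of the polydisc $v(z_i)\ge\delta$.

The line spanned by $t(x_0)\bmod p$ has order at most $h$, because its ideal contains that of any $6$-plane through it. So for each monomial $z^\alpha$ of degree $h$, some $W[z]$-linear combination $f_\alpha$ of the generators of $I_t$ agrees with $z^\alpha$ modulo $p$ in degrees up to $h$. By the estimates for the Taylor series, $f_\alpha-z^\alpha$ has Gauss valuation greater than $h\delta$ on the polydisc.

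By successive approximation, the monomials of degree less than $h$ span the quotient by $I_t$. Thus $I_t$ has at most $c$ zeros. All conjugates of $x$ over $E_0$ are among them. ∎

*Proof of Theorem 1.3.* The set $Z$ of Lemma 4.3(b) is defined over $K$ and differs from $X$. Put $U=X\smallsetminus Z$. By Lemma 4.3, $U$ has order at most $h$ for some $h$. This is an open condition, so it holds on a smooth model $\mathcal U$ over some $\mathcal O_K[1/N]$. Make $N$ divisible by the discriminant of $K$ and by all primes up to $50c$, and apply Proposition 5.1. ∎

## 6. A finiteness criterion

We call a closed point $x$ of $S_{\mathbb F_p}$ *crowded* if the Frobenius of $A_x$, over the residue field of $x$, has an eigenvalue of multiplicity greater than $g/5$ on $H^1$.

**Proposition 6.1.** *Let $g\ge32$. Let $X\subset S_K$ be smooth, projective and geometrically irreducible, of dimension $1\le r\le g/10$, and suppose that it satisfies (M1) and (M2). Let $\mathfrak p$ be a prime of $K$ with $K_{\mathfrak p}=\mathbb Q_p$. Assume the following.*

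(a) *$X$ has a smooth projective model $\mathcal X\subset S_{\mathbb Z_p}$ of order at most $h$, and $p>50c$, with $c$ as in Section 5.*

(b) *The special fibre of $\mathcal X$ has no crowded point of degree at most $9$.*

*Then $X(\overline K)$ contains only finitely many exceptional points.*

*Proof.* Embed $\overline K$ in $\overline{\mathbb Q}_p$ above $\mathfrak p$. Fix $\sigma\in\mathrm{Gal}(\mathbb Q_p)$ inducing the $p$-th power map on $\kappa$. For $x\in X(\overline K)$, let $k(x)$ be the minimum of $10$ and the length of the $\sigma$-orbit of $x$.

Suppose that there are infinitely many exceptional points. Then there is an infinite set $\Sigma$ of them with the following properties.

* The number $k=k(x)$ is constant on $\Sigma$.
* All points of $\Sigma$ reduce into one affine open subset $\mathcal V\subset\mathcal X$, which has étale coordinates $z_1,\dots,z_r$ over $\mathbb Z_p$.
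* If $k<10$, then all points of $\Sigma$ have the same reduction $\bar x\in\mathcal X(\mathbb F_{p^k})$.

*Step 1: an affinoid containing the conjugates.* Let $\varphi$ be the lift of Frobenius to the formal completion of $\mathcal V$ with $\varphi^*z_i=z_i^p$. Put
$$\mathcal T=\{(x_0,\dots,x_{k-1})\in\mathcal V(\mathcal O)^k:\ x_{i+1}\equiv\varphi(x_i)\bmod p^\delta\}.$$
This is an affinoid open subset of $X^k_{\mathbb C_p}$. It is isomorphic to the product of a closed polydisc with the rigid generic fibre of $\mathcal V$. If $k<10$, we also impose $x_0\equiv\tilde x\pmod{p^\delta}$, for a fixed lift $\tilde x\in\mathcal V(W)$ of $\bar x$.

Every $a\in\mathcal V(W)$ satisfies $\sigma a\equiv\varphi(a)\pmod p$. So Proposition 5.1 shows that
$$(x,\sigma x,\dots,\sigma^{k-1}x)\in\mathcal T\qquad\text{for all }x\in\Sigma .$$

Transport from $x_{i+1}$ to $\varphi(x_i)$, followed by the Frobenius $\varphi^*\mathcal H\to\mathcal H$, defines horizontal analytic similitudes $\Psi_i:\mathcal H_{x_{i+1}}\to\mathcal H_{x_i}$ on $\mathcal T$. We obtain Lagrangians
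$$L_i=\Psi_0\cdots\Psi_{i-1}(\mathrm{Fil}^1\mathcal H_{x_i})\subset\mathcal H_{x_0},\qquad 0\le i<k .$$

If $k=10$, let $Y$ be the invariant subset of Proposition 3.3(a).

If $k<10$, identify $\mathcal H_{x_0}$ with $\mathcal H_{\tilde x}$ by transport. Let $F$ be the Frobenius of $A_{\bar x}$ over $\mathbb F_{p^k}$, acting on this space. It is semisimple. It is also a power, with exponent at most $k$, of the Frobenius over the residue field of $\bar x$. By (b), its eigenvalues therefore have multiplicity at most $kg/5$. Let $Y$ be the subset of Proposition 3.3(b).

In both cases $\operatorname{codim}Y\ge kr$. The condition $(L_0,\dots,L_{k-1})\in Y$ defines a closed analytic subset $\mathcal Z\subset\mathcal T$.

*Step 2: the tuples coming from $\Sigma$ lie in $\mathcal Z$.* Let $x\in\Sigma$. Put $E=\mathbb Q_p(x)$, and let $E'$ be its maximal unramified subfield. The representation $V=H^1(A_x,\mathbb Q_p)$ of $\mathrm{Gal}(E)$ is crystalline. On the tensor category it generates, consider the fibre functors
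$$\omega_i=D_{\rm cris}\otimes_{E',\sigma^i}\mathbb C_p=D_{\rm dR}\otimes_{E,\sigma^i}\mathbb C_p .$$
Each carries a Hodge filtration, and $\omega_i(V)=\mathcal H_{\sigma^ix}$. The crystalline Frobenius gives tensor isomorphisms $\omega_{i+1}\to\omega_i$, which equal $\Psi_i$ on $V$.

So every $L_i$ comes from an exact tensor filtration of $\omega_0$. Such a filtration is split by a cocharacter of $\mathrm{Aut}^\otimes(\omega_0)$ (cf. [Sa, IV.2.4]).

Choose an isomorphism over $\mathbb C_p$ between the étale fibre functor and $\omega_0$. It carries $G_{x,p}$ to a subgroup $H\subset\mathrm{GSp}(\mathcal H_x)$ containing $\mathrm{Aut}^\otimes(\omega_0)$. The group $H$ is small because $x$ is exceptional, and all $L_i$ are adapted to it. If $k<10$, then $\sigma^k$ is the identity on $E$. In that case $F$ is the value on $V$ of the tensor automorphism $\omega_0=\omega_k\to\omega_0$, and so $F\in H$. Hence $(L_0,\dots,L_{k-1})\in Y$.

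*Step 3: conclusion.* Since $\mathcal T$ is affinoid, $\mathcal Z$ has finitely many irreducible components. One of them contains infinitely many of our tuples. On this component the projections $x_i$ are nonconstant and pairwise distinct.

Choose a smooth point of the component at which the $x_i$ are distinct and all have nonzero differential. A general formal arc $\gamma$ through this point has nonconstant and pairwise distinct components. The $\Psi_i$ are horizontal, so the period of $\gamma$ lies in a translate of $Y$.

Identify $\mathbb C_p$ with $\mathbb C$ over $K$. Lemma 4.1 then gives $\operatorname{codim}Y<kr$, a contradiction. ∎

## 7. Counting crowded points

**Proposition 7.1.** *Let $g\ge120$ and $q=p^f$. The number of crowded points of degree $f$ on $S_{\mathbb F_p}$ is $O(q^{m-g/110})$. The implied constant depends only on $g$ and $n$.*

*Proof.* Let $G=\mathrm{USp}(2g)$. For $x\in S(\mathbb F_q)$, let $\vartheta_x$ be the conjugacy class in $G$ of the normalized Frobenius.

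Let $V_\lambda$ be a nontrivial irreducible representation of $\mathrm{Sp}_{2g}$, with character $\chi_\lambda$. By Borel's vanishing theorem [Bo], in the explicit range of [Ts], we have $H^i(\Gamma,V_\lambda)=0$ for $i<g-1$ and every subgroup $\Gamma$ of finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$.

The manifold $S(\mathbb C)$ is a classifying space of such a group, and it has the homotopy type of a finite complex. By Poincaré duality, $H^i_c(S_{\mathbb C},V_\lambda)$ vanishes for $i>2m-(g-1)$, and its total dimension is $O(\dim V_\lambda)$. The same holds over $\overline{\mathbb F}_p$, because $S$ has a smooth compactification with relative normal crossings boundary over $\mathbb Z[\zeta_n,1/n]$ (cf. [FC]). The trace formula and Deligne's bound on weights [De2] now give
$$\sum_{x\in S(\mathbb F_q)}\chi_\lambda(\vartheta_x)=O\big(\dim V_\lambda\cdot q^{m-(g-1)/2}\big), \tag{4}$$
uniformly in $\lambda$ and $q$. Moreover $\#S(\mathbb F_q)=O(q^m)$.

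Let $\mathcal B\subset G$ be the compact semialgebraic set of elements having an eigenvalue of multiplicity greater than $g/5$. An eigenvalue of multiplicity $\nu$ imposes $\nu^2-1$ real conditions if it differs from $\pm1$, and $\nu(\nu+1)/2$ otherwise. So $\mathcal B$ has codimension at least $\beta=g^2/50$. For a bi-invariant metric, its $\epsilon$-neighbourhood therefore has volume $O(\epsilon^\beta)$ (cf. [Wo]).

Convolve the indicator function of this neighbourhood with a smooth central bump function of radius $\epsilon$ and integral one. We obtain a smooth class function $\phi\ge0$ which equals $1$ on $\mathcal B$ and satisfies
$$\int_G\phi=O(\epsilon^\beta),\qquad\|(1+\Delta)^{s/2}\phi\|_2=O(\epsilon^{-s}).$$
Here $\Delta$ is the positive Laplacian and $s$ is the least even integer greater than $\frac12\dim G$. Thus $s\le g^2+g/2+2$.

Write $\phi=\sum_\lambda\phi_\lambda\chi_\lambda$, and let $\Delta_\lambda$ be the eigenvalue of $\Delta$ on $\chi_\lambda$. By Weyl's law, the series $\sum_\lambda(\dim V_\lambda)^2(1+\Delta_\lambda)^{-s}$ converges. The Cauchy–Schwarz inequality then gives $\sum_\lambda|\phi_\lambda|\dim V_\lambda=O(\epsilon^{-s})$. By (4),
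$$\#\{x\in S(\mathbb F_q):\vartheta_x\subset\mathcal B\}\le\sum_x\phi(\vartheta_x)=O\Big(q^m\big(\epsilon^\beta+\epsilon^{-s}q^{-(g-1)/2}\big)\Big).$$
Choose $\epsilon$ with $\epsilon^{\beta+s}=q^{-(g-1)/2}$. For $g\ge120$ we have $\beta+s\le1.025\,g^2$. So the exponent saved is
$$\frac{\beta(g-1)}{2(\beta+s)}\ \ge\ \frac{g-1}{102.5}\ \ge\ \frac g{110}.\qquad∎$$

## 8. Proof of the main theorem

*Proof of Theorem 1.2.* By Lemmas 4.4 and 4.3(a), all pairs with $\dim\Pi=6$ have finite order in the family $(X_b)_{b\in B^\circ}$. By the remarks after Definition 4.2, there is one bound $h$ for the whole family.

Spreading out, we find an integer $N$ and a nonzero polynomial $P\in\mathbb Z[B]$ with the following properties. The locus $P\ne0$ in $B_{\mathbb Q}$ is contained in $B^\circ$. Over $B[1/(NP)]$, the family is smooth and projective, is contained in $S$, and has order at most $h$. Let $c$ be attached to $h$ and $r$ as in Section 5.

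Let $\mathfrak p\nmid N$ be a prime of $K$ with $K_{\mathfrak p}=\mathbb Q_p$ and $p>50c$. Proposition 6.1 applies to $X_b$, for $b\in B(\mathcal O_K)$, unless the reduction $\bar b\in B(\mathbb F_p)$ has one of the following properties:

1. $P(\bar b)=0$;
2. $X_{\bar b}$ contains a crowded point of degree at most $9$.

The first property holds for a proportion $O(1/p)$ of the $\bar b$.

For the second, fix a closed point of degree $f\le9$ in the ambient projective space. Forms of degree at least $8$ surject onto its residue field. So the point lies on $X_{\bar b}$ for a proportion exactly $p^{-f(m-r)}$ of the $\bar b$. By Proposition 7.1, the second property holds for a proportion at most
$$\sum_{f=1}^9O\big(p^{f(m-g/110)}\,p^{-f(m-r)}\big)=O\big(p^{\,r-g/110}\big).$$

Hence the set of $b$ for which the conclusion fails has upper density $O(p^{-1}+p^{\,r-g/110})$, with a constant independent of $p$. We have $r\le g/120<g/110$, and there are arbitrarily large primes $\mathfrak p$ of the required kind. So this set has density zero. ∎
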